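\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}} \def\R{{\mathbb R}} \def\C{{\mathbb C}}
\def\CP{{\C P}}
\def\H{{\mathcal H}} \def\P{{\mathcal P}} \def\G{{\mathcal G}}
\def\B{{\mathcal B}} \def\Co{{\mathcal C}}
\def\vol{\operatorname{vol}} \def\area{\operatorname{area}}
\def\stsys{\operatorname{stsys}} \def\confsys{\operatorname{confsys}}
\def\PD{\operatorname{PD}} \def\inte{\operatorname{int}}
\def\kc{\kappa_{\rm conf}} \def\ks{\kappa_{\rm st}}

\begin{document}

\title[Linear growth of four-manifold systoles]
{Linear growth of four-manifold systoles and surjectivity of the period map}
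\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
M.~Katz proved in 2003, assuming surjectivity of the period map, that
the largest squared conformal 2-systole of the plane blown up at $n$
points lies between constant multiples of $\sqrt n$ and of $n$.  We
show that the growth is linear in the second Betti number $b$, for all
closed oriented 4-manifolds with indefinite intersection form and with
no hypothesis.  The lower bound is asymptotic to $b/2\pi e$.  Linear
growth holds even for the stable systolic ratio, which was not known to
be unbounded.  For definite forms, the optimal stable ratio is
exactly~$2$.  We also prove that the period map of every closed
oriented 4-manifold is surjective.  The idea is to write the cup
product form as a signed sum of squares, and to realize each square by
a Hopf map on a small ball, leaving almost no volume outside the balls.
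\end{abstract}

\maketitle
\tableofcontents

\section{Order of growth, surjectivity conjecture, and main theorem}

For Riemann surfaces, the maximum of the squared conformal systole is
{\it logarithmic} in the genus, by a theorem of P.~Buser and P.~Sarnak
\cite{BS}.  M.~Katz \cite{Ka} found that the analogous quantity in
dimension four can grow {\it polynomially} in the Betti number, with an
exponent between $\frac12$ and~$1$.  We show that the exponent is~$1$.

Throughout, $X$ is a smooth, closed, connected, oriented 4-manifold
with $b=b_2(X)\ge1$.  We set
\[
\kc(X)=\sup_g\,\confsys_2(g)^2,\qquad
\ks(X)=\sup_g\,\frac{\stsys_2(g)^2}{\vol(g)},
\]
where $g$ ranges over smooth metrics on $X$.  The conformal and stable
systoles are recalled in Section~\ref{norms}.  The main theorem of
\cite{Ka} asserts that
\begin{equation}\label{katz}
C^{-1}\sqrt n<\kc\left(\CP^2\# n\overline{\CP}^2\right)<Cn,
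\end{equation}
provided that the period map of these manifolds is surjective.

\begin{theorem}\label{T}
There is a numerical constant $C>0$ such that every $X$ with indefinite
intersection form satisfies
\begin{equation}\label{main}
C^{-1}b\le\ks(X)\le2\,\kc(X)\le\tfrac43\,b .
\end{equation}
Moreover, if $b$ exceeds a numerical constant and
$\theta_b=1-\frac{10\log b}{b}$, then
\begin{equation}\label{asymp}
\kc(X)\ge\theta_b^2\,\frac{b}{2\pi e},\qquad
\ks(X)\ge\theta_b^2\,\frac{b}{2e^2}.
\end{equation}
\end{theorem}

This answers Questions 1.4 and 1.5 of \cite{Ka} affirmatively.  It
also answers, negatively, the question of V.~Bangert and M.~Katz
\cite[Question~2.6]{BK} whether $\ks$ is bounded over all 4-manifolds.
Note that $\kc(X)$ is at most the Hermite constant $\gamma_b$.
Replacing $1/2\pi e$ in \eqref{asymp} by a larger constant would
therefore improve the Minkowski--Hlawka packing density by an
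exponential factor, whereas the recent improvements \cite{Kl,GGS} are
polynomial.

Let $\G$ be the space of maximal positive subspaces of $H^2(X,\R)$.
The {\it period map} $\P$ sends a metric to the point of $\G$
represented by its selfdual harmonic forms.  Our second result is the
general form of the surjectivity conjecture of Katz, as stated in the
introduction of \cite{Sc}.

\begin{theorem}\label{S}
The period map of $X$ is surjective.
\end{theorem}

The definite case behaves differently.  Here $\ks\le2$, and Bangert,
Katz, S.~Shnider and S.~Weinberger \cite[Question~3.7]{BKSW} asked
whether $\ks(n\CP^2)$ tends to zero.  It does not.

\begin{theorem}\label{D}
If the intersection form of $X$ is definite, then $\ks(X)=2$.
\end{theorem}

Several earlier results bear on these theorems.  M.~Hamilton \cite{Ha},
using work of D.~Gay and R.~Kirby \cite{GK}, removed the hypothesis from
\eqref{katz} and extended it to all odd forms with $b^+=1$, still with a
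lower bound of order $\sqrt b$.  C.~Scaduto \cite{Sc} proved that $\P$
always has dense image, so that $\kc$ depends only on the intersection
form, and that $\P$ is onto if $b^+=1$ or $b^-=1$.  Thus
Theorem~\ref{S} is new when $b^+,b^-\ge2$.  M.~Brunnbauer \cite{Br}
proved that $\ks$ also depends only on the intersection form.  On the
arithmetic side, N.~Afkhami-Jeddi, H.~Cohn, T.~Hartman and A.~Tajdini
\cite{ACHT} obtained the constant $1/2\pi e$ for even unimodular
lattices of signature zero, by Siegel averaging.  Combined with
\cite{Sc}, their result gives the asymptotic conformal bound for that
class of forms.  Siegel averaging had been proposed for the
blow-ups in \cite[Question~1.4]{Ka}.

\begin{question}
Do the ratios $\kc(X)/b$ and $\ks(X)/b$ have limits as $b\to\infty$
through indefinite forms?  We determine only their order of magnitude.
\end{question}

Section~\ref{idea} outlines the argument, and Section~\ref{norms} fixes
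notation and proves the upper bounds.  Section~\ref{thin} builds metrics
from vector-valued 2-forms, and Section~\ref{fill} builds the forms.
Section~\ref{stable} applies them to the stable norm and settles the
definite case.  Section~\ref{codes} contains the lattice estimate.
Section~\ref{family} constructs the families of metrics needed for
surjectivity.  Theorems \ref{S} and~\ref{T} are proved in
Section~\ref{end}.

\section{Two classical theorems and idea of proof}\label{idea}

We rely on the following results; see \cite[Chapters II and V]{MH} and,
for the second, \cite{Wh2}.

\begin{theorem}\label{class}
An indefinite unimodular lattice is determined up to isometry by its
rank, signature and parity.  It is an orthogonal sum either of copies of
$\langle\pm1\rangle$, or of hyperbolic planes and copies of $\pm E_8$.
\end{theorem}

\begin{theorem}[J.~H.~C.~Whitehead]\label{white}
The group $\pi_3$ of a finite bouquet of 2-spheres is free abelian.  A
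basis consists of the Hopf maps to the individual spheres and the
Whitehead products of the unordered pairs of distinct spheres.
\end{theorem}

The {\em first\/} step is geometric.  Suppose the cup product form is
written as a signed sum of squares of homology classes $u_j$.  Using
Theorem~\ref{white}, we represent all of $H^2(X,\R)$ by closed forms
which have a common kernel outside a union of balls, and which are
proportional to one another on each ball.  Only the balls require
volume.  If the $u_j$ form an orthonormal basis, the resulting metric
has volume close to $b/2$, and its stable norm dominates the
$\ell^1$-norm in that basis.  The control of volume through maps and
cell structures follows I.~Babenko \cite{Ba} and Brunnbauer \cite{Br}.
Multiplying middle-dimensional classes in order to simplify an attaching
map is a device of Katz and A.~Suciu \cite{KS}, also used in
\cite{BKSW}.

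The {\em second\/} step is arithmetic.  We choose the basis so that all
nonzero lattice vectors have $\ell^1$-norm at least of order $b$.  The
systolic ratio is then at least of order $b^2/b$.  As in \cite{Ka},
Theorem~\ref{class} serves to identify a well-chosen lattice with the
homology of $X$.

The {\em third\/} step makes the geometric construction continuous in
the period point, by spreading it over many identical balls and
modifying only a bounded number of them at a time.  Surjectivity then
follows from a degree argument, as it does in \cite{Sc} for a different
family of metrics.

\section{Norms in cohomology and systolic upper bounds}\label{norms}

Let $W=H_2(X,\R)$, with intersection form $x\cdot y$, and let
$L\subset W$ be the unimodular lattice of integer classes.  Thus
$W^*=H^2(X,\R)$, and Poincar\'e duality $\PD$ maps the integer lattice
$L^*$ onto $L$.  We regard symmetric tensors in $W\otimes W$ as
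quadratic forms on $W^*$, and write $u^2$ for the form $a\mapsto a(u)^2$.
Let $Q(a)=\int_Xa\cup a$.  For $V\in\G$, consider the positive definite
form
\[
N_V(a)=Q(a^+)-Q(a^-),\qquad a=a^++a^-\in V\oplus V^\perp .
\]
It has determinant $1$ in a basis of $L^*$.  Since $V$ is the
$(+1)$-eigenspace of $Q^{-1}N_V$, the map $V\mapsto N_V$ is a
homeomorphism onto its image.

If $v_1,\dots,v_b$ is an orthogonal basis of $W$, and $V$ is spanned by
the Poincar\'e duals of the $v_j$ with $v_j\cdot v_j>0$, then
\begin{equation}\label{diag}
Q=\sum_j\frac{v_j^2}{v_j\cdot v_j},\qquad
N_V=\sum_j\frac{v_j^2}{|v_j\cdot v_j|}.
\end{equation}
We call the basis {\it orthonormal} if moreover $v_j\cdot v_j=\pm1$.
Every orthogonal basis is a limit of rational orthogonal bases: apply
the Gram--Schmidt process, without normalizing, to nearby rational
vectors.  In particular, rational subspaces are dense in $\G$.  For
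rational $V$, rescaling the basis vectors in \eqref{diag} gives
\begin{equation}\label{rat}
Q=\sum_j\pm c_ju_j^2,\qquad N_V=\sum_jc_ju_j^2,
\end{equation}
with $u_j\in L\setminus\{0\}$ and positive rational $c_j$.

By Hodge theory, the squared $L^2$-norm of a class $a\in W^*$ is
\begin{equation}\label{hodge}
N_{\P(g)}(a)=\min\left\{\int_X|\alpha|_g^2\,d\vol_g\;:\;
d\alpha=0,\ [\alpha]=a\right\}.
\end{equation}
This formula shows that $\P$ is continuous for the $C^0$ topology on
metrics.  The {\it conformal systole} is defined by
$\confsys_2(g)^2=\min N_{\P(g)}(a)$, over $a\in L^*\setminus\{0\}$.

The {\it stable norm} of $x\in W$ is the infimum of the areas of real
Lipschitz cycles representing $x$.  It is dual to the comass norm
\cite[4.10]{Fe}.  Write $\lambda_1(L,\|\;\|)$ for the least norm of a
nonzero vector of $L$.  The {\it stable systole} $\stsys_2(g)$ is
$\lambda_1$ for the stable norm.  The next lemma is known, cf.\
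\cite{Ka,BKSW}.

\begin{lemma}\label{upper}
We have $\ks(X)\le2\kc(X)\le2\gamma_b$.
\end{lemma}

\begin{proof}
In a suitable orthonormal coframe, a 2-form in dimension four reads
$s\,dx_1\wedge dx_2+t\,dx_3\wedge dx_4$.  Hence
\begin{equation}\label{comass}
|\beta|^2\le2\operatorname{comass}(\beta)^2 .
\end{equation}
Let $\alpha$ be the harmonic form in the class $a$, and let $\beta$ be a
closed form of comass at most $1$.  Then
$\int\alpha\wedge\beta\le(2\vol(g)N_{\P(g)}(a))^{1/2}$.  The right side
therefore bounds the stable norm of $\PD(a)$, which proves the first
inequality.  The second holds because $N_{\P(g)}$ has determinant~$1$.
\end{proof}

\section{Thin forms and metrics of small volume}\label{thin}

Let $\Omega$ be a smooth $W$-valued 2-form on a compact 4-manifold $Y$,
possibly with boundary.  Each $a\in W^*$ gives a scalar form
$a(\Omega)$.  We write $\Omega^2$ for the tensor-valued 4-form
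$a\mapsto a(\Omega)\wedge a(\Omega)$.  The {\it energy} of $\Omega$ in a
metric $g$ is the quadratic form
\[
E(\Omega,g)(a)=\int_Y|a(\Omega)|_g^2\,d\vol_g .
\]

\begin{definition}
The form $\Omega$ is {\it thin} at a point if $\iota_\xi\Omega=0$ for
some nonzero tangent vector $\xi$ at that point.  It has {\it type}
$(u_1,\dots,u_m)$, where $m\ge0$ and $u_j\in W\setminus\{0\}$, if there
are disjoint closed balls $B_1,\dots,B_m\subset\inte Y$ such that
$\Omega$ is thin outside their union, while
\[
\Omega|_{B_j}=u_j\,\omega_j,\qquad
\int_{B_j}|\omega_j\wedge\omega_j|=1,
\]
for some scalar 2-forms $\omega_j$.
\end{definition}

Note that $\Omega^2$ vanishes wherever $\Omega$ is thin.

\begin{lemma}\label{metric}
Let $\Omega$ have type $(u_1,\dots,u_m)$.  Let $\|\;\|$ be a norm on $W$,
with dual norm $\|\;\|_*$, and let $\delta>0$.  Then $Y$ has a smooth
metric $g$ such that
\begin{enumerate}
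\item $\|\Omega(\xi,\zeta)\|\le|\xi\wedge\zeta|_g$ for all tangent
vectors $\xi,\zeta$ at any point;
\item $\vol_g(B_j)\le\frac12\|u_j\|^2+\delta$ for all $j$, and
$\vol_g(Y\setminus\bigcup B_j)\le\delta$;
\item $E(\Omega,g)\le\sum_ju_j^2+2(m+1)\delta\,\|\;\|_*^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu$ be the density equal to
$\frac12\|u_j\|^2|\omega_j\wedge\omega_j|$ on $B_j$ and to zero outside
the balls.  It is continuous, because $\Omega^2$ vanishes on
$\partial B_j$.  Fix a smooth positive density $\mu$ and $\epsilon>0$.

We claim that each $T_xY$ has an inner product satisfying (1), with
volume density less than $\nu(x)+\epsilon\mu(x)$.  If $\nu(x)>0$, then
$x$ lies in some $B_j$ and $\|u_j\|\omega_j$ is nondegenerate at $x$.
Declare a symplectic basis for this form to be orthonormal.  Then (1)
holds and the density is $\nu(x)$.  If $\nu(x)=0$, then $\Omega$ has a
kernel vector $\xi_0$ at $x$.  Choose a complement $T'$ to $\xi_0$, with
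an inner product so large that (1) holds on $T'$.  Declare $\xi_0$
orthogonal to $T'$ and very short.  The projection to $T'$ preserves
$\Omega$ and does not increase area, so the claim follows.

After a slight rescaling, (1) is strict on every 2-plane.  Both
properties then persist near $x$ for any smooth extension of the inner
product.  We obtain a finite open cover $\{U_i\}$ of $Y$, and metrics
$g_i$ on $Y$ having both properties on $U_i$.  Choose compact sets
$K_i\subset U_i$ which still cover $Y$, such that
$Z=\bigcup(U_i\setminus K_i)$ has volume less than $\epsilon$ in the
metric $\sum g_i$.  Let $\psi_i:Y\to[0,1]$ be smooth, supported in $U_i$
and equal to $1$ on $K_i$.  The functions
$\chi_i=\psi_i\prod_{l<i}(1-\psi_l)$ form a partition of unity, and take
only the values $0$ and $1$ outside $Z$.

Set $g=\sum\chi_ig_i$.  Since $\sqrt{\det}$ is concave on positive
definite $2\times2$ matrices, $g$ satisfies (1).  Every measurable set
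$A$ has
\[
\vol_g(A)\le\int_A\nu+\epsilon\mu(Y)+\epsilon,
\]
which gives (2) for small $\epsilon$.  Finally, (1) and \eqref{comass}
give $|\omega_j|^2\le2\|u_j\|^{-2}$ on $B_j$, and
$|a(\Omega)|^2\le2\|a\|_*^2$ everywhere.  So $B_j$ contributes at most
$a(u_j)^2+2\delta\|a\|_*^2$ to the energy, and the complement of the
balls at most $2\delta\|a\|_*^2$.  This proves (3).
\end{proof}

\section{Maps to a bouquet of spheres and their fillings}\label{fill}

Fix a basis $e_1,\dots,e_b$ of $L$.  Let $S$ be the one-point
compactification of a disjoint union of $b$ oriented planes.  It is a
bouquet of 2-spheres, and we identify $H_2(S,\Z)$ with $L$ by means of
the basis.  Let $\sigma$ be the $W$-valued form equal to $e_s\sigma_s$
on the $s$-th plane, where $\sigma_s$ is a compactly supported 2-form of
integral~$1$.

Call a continuous map $f$ from a manifold to $S$ {\it smooth} if it is
smooth on the preimage of the planes.  Then $f^*\sigma$, extended by
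zero, is a smooth closed form, and its integral over a 2-cycle $z$ is
$f_*[z]\in W$.  On a 4-manifold it is thin everywhere.  Any continuous
map is homotopic to a smooth one, relative to a closed set near which it
is already smooth.  Indeed, one approximates it on the preimage of the
planes with bounded Euclidean error, and such an error does not affect
continuity at infinity.

Let $D\subset\R^4=\C^2$ be the closed unit ball, and $\varpi$ the radial
projection to $S^3$.

\begin{definition}
A {\it filling} of a smooth map $f:S^3\to S$ is a smooth closed
$W$-valued 2-form $\Theta$ on $D$ which equals $(f\circ\varpi)^*\sigma$
near $\partial D$.
\end{definition}

Write $f^*\sigma=dA$ on $S^3$.  Cutting off $\varpi^*A$ shows that
fillings exist.  By Stokes' theorem, the quadratic form
\[
\H(f)=\int_D\Theta^2,\qquad\text{that is,}\qquad
\H(f)(a)=\int_{S^3}a(A)\wedge a(dA),
\]
does not depend on the filling.  This is Whitehead's integral formula
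for the Hopf invariant \cite{Wh1}.  Since $F^*\sigma$ has square zero
for every smooth map $F$ from a 4-manifold to $S$, the invariant $\H$
defines a homomorphism on $\pi_3(S)$.  Its matrix entries are the
linking numbers of regular fibers.  Thus its values on the basis of
Theorem~\ref{white} are $\pm e_s\otimes e_s$ and
$\pm(e_s\otimes e_t+e_t\otimes e_s)$.  Consequently {\it $\H$ maps
$\pi_3(S)$ isomorphically onto the group of symmetric tensors in
$L\otimes L$}.

\begin{lemma}\label{split}
Let $f,f_1,\dots,f_m:S^3\to S$ be smooth, with $\H(f)=\sum\H(f_j)$.  Let
$D_1,\dots,D_m\subset\inte D$ be disjoint round balls, identified with
$D$ by homotheties.  There is a thin closed form on
$D\setminus\bigcup\inte D_j$ which, together with any fillings of the
$f_j$ on the $D_j$, makes up a filling of $f$.
\end{lemma}

\begin{proof}
The space $S$ is simply connected, and $[f]=\sum[f_j]$ in $\pi_3(S)$.
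Hence the boundary values $f,f_1,\dots,f_m$ extend to a map
$F:D\setminus\bigcup\inte D_j\to S$.  We may take $F$ smooth, and
radially constant near each boundary sphere.  The required form is
$F^*\sigma$.
\end{proof}

\begin{lemma}\label{hopf}
For each $u\in L\setminus\{0\}$ and each sign, there is a smooth map $f$
with $\H(f)=\pm u^2$ which has a filling of type $(u)$.
\end{lemma}

\begin{proof}
Let $\eta:\C^2\setminus\{0\}\to\CP^1$ be the Hopf projection, let
$r=|z|$, and let
$\alpha=(2\pi r^2)^{-1}\sum_{i=1}^2(x_i\,dy_i-y_i\,dx_i)$.  Then
$d\alpha=\eta^*\omega_0$ for an area form $\omega_0$ of integral $1$,
and $\int_{S^3}\alpha\wedge d\alpha=1$.  Choose a smooth map
$\phi:\CP^1\to S$ in the homology class $u$.  Then
$\phi^*\sigma=u\,\omega_0+d\beta$ for some $W$-valued 1-form $\beta$.

Let $\varphi(r)$ be a nondecreasing smooth function, equal to $0$ near
$r=0$ and to $1$ for $r\ge\frac12$.  Let $\chi(r)$ be smooth, equal to
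$0$ for $r\le\frac12$ and to $1$ near $r=1$.  Then
\[
\Theta=u\,d(\varphi\alpha)+d(\chi\,\eta^*\beta)
\]
is a filling of $f=\phi\circ\eta|_{S^3}$.  For $r\ge\frac12$ it is
pulled back from the 3-manifold $[\frac12,1]\times\CP^1$, and is
therefore thin.  For $r\le\frac12$ it equals $u\,\omega$, where
$\omega=d(\varphi\alpha)$.  The form
$\omega\wedge\omega=2\varphi\varphi'\,dr\wedge\alpha\wedge d\alpha$ is
nonnegative and has integral $1$.  Thus $\Theta$ has type $(u)$ and
$\H(f)=u^2$.  A reflection of $\R^4$ gives the other sign.
\end{proof}

The two lemmas together yield the following.

\begin{corollary}\label{type}
If $\H(f)=\sum_{j=1}^m\pm u_j^2$ with $u_j\in L\setminus\{0\}$, then $f$
has a filling of type $(u_1,\dots,u_m)$.\qed
\end{corollary}

We now embed a neighborhood of $D$ in $X$, preserving orientation.

\begin{lemma}\label{outside}
For each integer $k\ge1$ there are a smooth map $f:S^3\to S$ with
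$\H(f)=k^2Q$, and a thin closed form on $X\setminus\inte D$, with the
following property.  Every filling of $f$ completes this form to a
smooth closed form $\Omega$ on $X$ satisfying
\begin{equation}\label{period}
[a(\Omega)]=k\,a\qquad\text{for all }a\in W^*.
\end{equation}
\end{lemma}

\begin{proof}
Lift the basis dual to $(e_s)$ to classes $a_s\in H^2(X,\Z)$.  The
classes $ka_s$ define a map $X\to(\CP^\infty)^b$.  The 3-skeleton of the
target is $S$, and $X\setminus\inte D$ has the homotopy type of a
complex of dimension at most $3$.  By cellular approximation we obtain a
map $F:X\setminus\inte D\to S$ with $[F^*\sigma_s]=ka_s$.  We may assume
that $F$ is smooth, and equal to $f\circ\varpi$ near $\partial D$ for
some $f$.

Complete $F^*\sigma$ by any filling $\Theta$ of $f$.  Restriction from
$X$ to $X\setminus\inte D$ is injective on $H^2$, so \eqref{period}
holds.  Since $\Omega^2=0$ outside $D$, we get
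$k^2Q=\int_X\Omega^2=\int_D\Theta^2=\H(f)$.
\end{proof}

\section{Prescribing the stable norm, and the definite case}\label{stable}

\begin{proposition}\label{real}
Suppose $Q=\sum_j\pm c_ju_j^2$ is a finite sum, with
$u_j\in L\setminus\{0\}$ and positive rational $c_j$.  For any norm
$\|\;\|$ on $W$ and any $\epsilon>0$, there is a metric on $X$ whose
stable norm is at least $\|\;\|$ and whose volume is at most
$\frac12\sum c_j\|u_j\|^2+\epsilon$.  In particular,
\begin{equation}\label{ratio}
\ks(X)\ge\frac{2\,\lambda_1(L,\|\;\|)^2}{\sum_jc_j\|u_j\|^2}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $k$ so that all $k^2c_j$ are integers.  Then $k^2Q$ is a signed
sum of squares in which $u_j$ occurs $k^2c_j$ times.  By
Lemma~\ref{outside} and Corollary~\ref{type}, there is a closed form
$\Omega$ of the corresponding type on $X$ satisfying \eqref{period}.
Apply Lemma~\ref{metric} to $\Omega$ and the norm $\frac1k\|\;\|$.  For
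small $\delta$, part (2) gives the volume bound.  By part (1), every
real Lipschitz 2-cycle $z$ satisfies
\[
\|[z]\|=\frac1k\left\|\int_z\Omega\right\|\le\area_g(z).\qedhere
\]
\end{proof}

\begin{corollary}\label{ell1}
Let $\|\;\|_1$ be the $\ell^1$-norm in an orthonormal basis
$v_1,\dots,v_b$ of $W$.  Then
$\ks(X)\ge\frac2b\,\lambda_1(L,\|\;\|_1)^2$.
\end{corollary}

\begin{proof}
Let $(v_j')$ be a rational orthogonal basis close to $(v_j)$.  Formula
\eqref{diag} for $(v_j')$ gives a decomposition as in the proposition,
for which the denominator of \eqref{ratio} is
$\sum\|v_j'\|_1^2/|v_j'\cdot v_j'|$.  This tends to $b$ as $v_j'\to v_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
By Donaldson's theorem \cite{Do}, a definite intersection form of a
smooth closed oriented 4-manifold is diagonal over $\Z$, whatever the
fundamental group.  Thus we may take $L=\Z^b$ and $Q=\pm\sum e_s^2$.
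Then $\kc(X)=1$, and $\ks(X)\le2$ by Lemma~\ref{upper}.  On the other
hand,
\[
Q=\pm\,2^{-b}\sum_{u\in\{-1,1\}^b}u^2 .
\]
In the $\ell^\infty$-norm, each $u$ in this sum has norm $1$, and
$\lambda_1(L)=1$.  Now \eqref{ratio} gives $\ks(X)\ge2$.
\end{proof}

\section{Self-dual codes and lattices without short vectors}\label{codes}

For $t\in\{1,2\}$, let $\rho_t$ be the radius of the $\ell^t$-ball of
volume $1$ in $\R^b$.  The inequality $\Gamma(x+1)\ge(x/e)^x$ gives
\begin{equation}\label{rho}
\rho_1=\frac{(b!)^{1/b}}2\ge\frac b{2e},\qquad
\rho_2^2=\frac{\Gamma(\frac b2+1)^{2/b}}\pi\ge\frac b{2\pi e}.
\end{equation}
Comparison with cubes shows that $\frac12\le\rho_t\le\frac b2$.

The next result is a Minkowski--Hlawka bound within a prescribed
isometry class of indefinite lattices.  Averaging over codes is a
standard route to bounds of this kind \cite{Lo}, and was applied to even
lattices of signature zero in \cite{ACD}.  Working modulo $p^2$ lets us
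treat all ranks, signatures and parities together.

\begin{proposition}\label{MH}
Let $L$ be indefinite, of sufficiently large rank $b$, and let
$t\in\{1,2\}$.  Then $W$ has an orthonormal basis in whose $\ell^t$-norm
$\lambda_1(L)\ge\theta_b\rho_t$.
\end{proposition}

\begin{proof}
Choose orthonormal coordinates summand by summand in
Theorem~\ref{class}, placing the two null generators of a hyperbolic
plane at $(1,\pm1)/\sqrt2$.  In these coordinates $L$ has covolume $1$,
its nonzero vectors have Euclidean length at least $1$, and it has a
basis of vectors of Euclidean length at most $\sqrt2$.  Let $\|\;\|$ be
the $\ell^t$-norm in these coordinates, and write $\rho=\rho_t$ and
$\theta=\theta_b$.  The fundamental parallelepiped lies in the ball of
radius $2b^{3/2}$ for this norm.  Comparing volumes, we find
\begin{equation}\label{count}
\#\{x\in L:\|x\|\le T\}\le\left(T/\rho+4b^{3/2}\right)^b .
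\end{equation}

Choose a prime $p$ with $b^4\le p\le2b^4$, and let $M=L/p^2L$.  Since
$p$ is odd, a unimodular form of rank at least $3$ over the $p$-adic
integers splits off a hyperbolic plane.  Hence
$M=(A\oplus A')\perp M_0$, where $A$ and $A'$ are totally isotropic and
free of rank $\tau\ge\frac b2-1$ over $\Z/p^2$.  The submodule
$\Co=A\oplus pM_0$ is totally isotropic, and
\[
|\Co|=p^b,\qquad|\Co\cap pM|=p^{b-\tau}.
\]
For $\gamma$ in the finite orthogonal group $O(M)$, set
\[
L_\gamma=\{\,y/p\;:\;y\in L,\ \gamma(y\bmod p^2L)\in\Co\,\}\subset W .
\]
This lattice is integral and has covolume $1$.  It has the parity of
$L$, because $pL\subset L_\gamma\subset p^{-1}L$ and $p$ is odd.  By
Theorem~\ref{class}, some isometry of $W$ carries $L$ onto $L_\gamma$.
It therefore suffices to find $\gamma$ such that $L_\gamma$ has no
nonzero vector of norm at most $\theta\rho$.

Let $x\in L\setminus pL$ and $i\in\{1,2\}$.  We claim that the
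$O(M)$-orbit of $x$ in $L/p^iL$ has at least $\frac12p^{i(b-1)}$
elements.  The cubic polynomial $v\mapsto(v\cdot v)(x\cdot v)$ is
nonzero modulo $p$, so its value is a unit for at least $(1-3/p)p^{ib}$
vectors $v\in L/p^iL$.  For each such $v$, the reflection in a lift of
$v$ belongs to $O(M)$, and sends $x$ to
\[
x-2\,\frac{x\cdot v}{v\cdot v}\,v .
\]
This image determines $v$ up to a unit, so it arises from at most $p^i$
vectors $v$.  The claim follows.

Now choose $\gamma$ uniformly at random.  A nonzero vector of $p^{-1}L$
is of one of three kinds.
\begin{enumerate}
\item It equals $y/p$ with $y\in L\setminus pL$.  By the claim for
$i=2$, it lies in $L_\gamma$ with probability at most
$2|\Co|\,p^{2-2b}=2p^{2-b}$.
\item It lies in $L\setminus pL$.  By the claim for $i=1$ and the
equivariant isomorphism $pM\simeq L/pL$, it lies in $L_\gamma$ with
probability at most $2|\Co\cap pM|\,p^{1-b}\le2p^{2-b/2}$.
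\item It lies in $pL$.  Then its norm is at least $p>\rho$.
\end{enumerate}
By \eqref{count}, the expected number of nonzero vectors of $L_\gamma$
of norm at most $\theta\rho$ does not exceed
\[
\begin{aligned}
2p^{2-b}&\left(p\theta+4b^{3/2}\right)^b
+2p^{2-b/2}\left(1+4b^{3/2}\right)^b\\
&\le8b^8\left[\left(\theta+4b^{-5/2}\right)^b
+\left(5b^{-1/2}\right)^b\right]\\
&\le8b^8\left[b^{-10}e^{4b^{-3/2}}+\left(5b^{-1/2}\right)^b\right].
\end{aligned}
\]
For large $b$ this is less than $1$, so a suitable $\gamma$ exists.
\end{proof}

\section{Approximating period points in families}\label{family}

\begin{proposition}\label{approx}
Let $\B\subset\G$ be compact, let $N_0$ be a positive definite form on
$W^*$, and let $\delta>0$.  There is a continuous family of smooth
metrics $g_V$ on $X$, parametrized by $V\in\B$, such that
\[
N_{\P(g_V)}\le N_V+5\delta N_0\qquad\text{for all }V\in\B .
\]
\end{proposition}

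\begin{proof}
{\it Step 1: finitely many models on a ball.}  Choose rational points
$V_1,\dots,V_r\in\G$ such that the open sets
$\{V:N_{V_i}<N_V+\delta N_0\}$ cover $\B$.  Let $w_1,\dots,w_r$ be a
continuous partition of unity on $\B$ subordinate to this cover.
Clearing denominators in \eqref{rat} and repeating vectors, we find an
integer $n\ge1$ and vectors $u_{ij}\in L\setminus\{0\}$ with
\[
n^2Q=\sum_j\pm u_{ij}^2,\qquad n^2N_{V_i}=\sum_ju_{ij}^2
\qquad(1\le i\le r).
\]
Fix a smooth map $f_0:S^3\to S$ with $\H(f_0)=n^2Q$.  By
Corollary~\ref{type} and Lemma~\ref{metric}(3), this one map has
fillings $\Theta_1,\dots,\Theta_r$, and $D$ has metrics $h_1,\dots,h_r$,
such that
\begin{equation}\label{pure}
E(\Theta_i,h_i)\le n^2(N_{V_i}+\delta N_0).
\end{equation}
For $\lambda$ in the standard simplex $\Delta\subset\R^r$, let
$h_\lambda=\sum\lambda_ih_i$.  By compactness, there is a constant $K$
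with
\begin{equation}\label{mixed}
E(\Theta_1,h_\lambda)\le Kn^2N_0\qquad\text{for all }\lambda\in\Delta .
\end{equation}

{\it Step 2: many copies of the ball.}  Choose an integer $k\geq 1$ with
$k^2\delta\ge rK$.  Apply Lemma~\ref{outside} with the integer $kn$.
The resulting map has invariant $k^2n^2Q=k^2\H(f_0)$, so
Lemma~\ref{split} applies to it with $k^2$ copies of $f_0$.  We obtain
disjoint balls $D_1,\dots,D_{k^2}\subset X$, each identified with $D$,
and a thin closed form $\Omega_0$ on $X_0=X\setminus\bigcup\inte D_l$.
Any choice of fillings of $f_0$ on the balls completes $\Omega_0$ to a
smooth closed form $\Omega$ with $[a(\Omega)]=kn\,a$.  Apply
Lemma~\ref{metric} to $\Omega_0$, with $m=0$, and extend the metric to
$X$.  This gives a metric $g'$ with
\begin{equation}\label{ext}
E(\Omega_0,g'|_{X_0})\le k^2n^2\delta N_0 .
\end{equation}

{\it Step 3: distributing the models.}  Given $V\in\B$, cut $[0,k^2]$
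into consecutive intervals $J_1,\dots,J_r$ of lengths
$k^2w_1(V),\dots,k^2w_r(V)$.  Let $\lambda^l(V)\in\Delta$ be the point
whose $i$-th coordinate is the length of $J_i\cap[l-1,l]$.  It depends
continuously on $V$.  Say that $D_l$ has {\it color $i$} if this
coordinate is $1$, and that $D_l$ is {\it mixed} if it has no color.  At
most $k^2w_i(V)$ balls have color $i$.  At most $r-1$ balls are mixed,
since for a mixed ball the interval $(l-1,l)$ contains a division point.

Let $\tilde g_V$ be the piecewise smooth metric equal to $g'$ on $X_0$
and to $h_{\lambda^l(V)}$ on $\inte D_l$.  Let $\Omega_V$ be the form
obtained from $\Omega_0$ by placing $\Theta_i$ on the balls of color
$i$, and $\Theta_1$ on the mixed balls.  This form serves only as a
competitor in \eqref{hodge}, and need not be continuous in $V$.  By
\eqref{pure}, \eqref{mixed} and \eqref{ext},
\[
\begin{aligned}
E(\Omega_V,\tilde g_V)
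&\le k^2n^2\sum_iw_i(V)(N_{V_i}+\delta N_0)
+rKn^2N_0+k^2n^2\delta N_0\\
&\le k^2n^2(N_V+4\delta N_0).
\end{aligned}
\]

{\it Step 4: smoothing.}  Let $\chi:X\to[0,1]$ be a smooth function,
independent of $V$, with compact support in $\bigcup\inte D_l$.  Then
$g_V=\chi\tilde g_V+(1-\chi)g'$ is a continuous family of smooth
metrics.  Only finitely many forms $\Omega_V$ occur, and the metrics
$g_V$ and $\tilde g_V$ are bilipschitz to $g'$ uniformly in $V$ and
$\chi$.  So the energy densities are uniformly bounded.  If $\chi=1$ on
all of $\bigcup D_l$ except a set of sufficiently small measure, we
obtain
\[
E(\Omega_V,g_V)\le k^2n^2(N_V+5\delta N_0)\qquad\text{for all }V\in\B .
\]
Since $a(\Omega_V)$ represents $kn\,a$, formula \eqref{hodge} shows that
the left side is at least $k^2n^2N_{\P(g_V)}$.
\end{proof}

\section{Surjectivity and proof of main theorem}\label{end}

\begin{proof}[Proof of Theorem~\ref{S}]
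If the form is definite, $\G$ is a point.  Otherwise, let $V_0\in\G$.
The points of $\G$ are the graphs of the strict contractions
$V_0\to V_0^\perp$.  Thus we may identify $\G$ with $\R^{b^+b^-}$, with
$V_0$ as the origin.  Let $\B$ be the closed unit ball, and choose a
positive definite form $N_0$ with $N_0\le N_V$ for all $V\in\B$.
Proposition~\ref{approx} gives $N_{\P(g_V)}\le(1+5\delta)N_V$.  The two
forms $N_{\P(g_V)}$ and $N_V$ have the same determinant, so that
\[
(1+5\delta)^{1-b}N_V\le N_{\P(g_V)}\le(1+5\delta)N_V .
\]
Recall that $V\mapsto N_V$ is a homeomorphism onto its image.  As $\B$
is compact, for small $\delta$ we have $|\P(g_V)-V|\le1$ for all
$V\in\B$.  The continuous map $V\mapsto V-\P(g_V)$ then sends $\B$ to
itself.  By Brouwer's theorem it has a fixed point $V$, and there
$\P(g_V)=0=V_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T}]
The last two inequalities of \eqref{main} follow from Lemma~\ref{upper}
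and the bound $\gamma_b\le\frac23b$, valid for $b\ge2$
\cite[(2.2)]{BK}.

Let $b$ be large.  Take the basis $(v_j)$ of Proposition~\ref{MH} for
$t=2$, and let $V$ be spanned by the Poincar\'e duals of its vectors of
positive square.  By \eqref{diag}, $N_V(a)$ is the squared $\ell^2$-norm
of $\PD(a)$ in this basis.  Theorem~\ref{S} provides a metric $g$ with
$\P(g)=V$.  (The density theorem of \cite{Sc} would suffice here to
bound the supremum.)  By \eqref{rho},
\[
\kc(X)\ge\confsys_2(g)^2\ge\theta_b^2\rho_2^2
\ge\theta_b^2\,\frac b{2\pi e}.
\]
Next, take the basis of Proposition~\ref{MH} for $t=1$.
Corollary~\ref{ell1} and \eqref{rho} give
\[
\ks(X)\ge\frac2b\,\theta_b^2\rho_1^2\ge\theta_b^2\,\frac b{2e^2}.
\]
This proves \eqref{asymp}, and also the first inequality of \eqref{main}
for large $b$.  By Theorem~\ref{class}, the remaining ranks account for
finitely many isometry classes of lattices.  For each of them,
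Corollary~\ref{ell1} gives a positive lower bound for $\ks$ depending
only on the lattice.  Enlarging $C$ completes the proof.
\end{proof}

\end{document}
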